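\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Rm}{Remark}[section]
\newtheorem{Cl}{Claim}
\newtheorem{Prop}{Proposition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathbb{W}}

\title[Maximal Riesz transforms in high dimensions]{Dimension-free weak type (1,1) estimates for maximal Riesz transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the maximal truncation of the vector of Riesz transforms on $\R^n$ is of weak type $(1,1)$ with a constant that does not depend on $n$. We reach the same conclusion for the maximal truncation of each Riesz transform of higher order, with a constant that depends only on the polynomial defining it.
\end{abstract}

\maketitle

\section{Introduction}

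In 1983 Stein \cite{St3} showed that the vector of Riesz transforms is bounded on $L^p(\R^n)$, $1<p<\infty$, uniformly in $n$. Duoandikoetxea and Rubio de Francia \cite{DR} extended this to transforms of higher order. Stein also asked whether the weak type $(1,1)$ constants stay bounded as $n$ grows \cite{St4}. Janakiraman \cite{J} obtained the bound $C\log n$ for each component, and in 2026 Ouyang, Spector and Stockdale \cite{OSS} answered the question for the whole vector by means of an obstacle problem. Endpoint estimates with universal constants have since been proved on Riemannian manifolds for the Riesz transform \cite{CJLL} and for the Poisson $g$-function \cite{LLL}.

Our subject is Stein's question for the \emph{maximal} Riesz transforms, the operators that control the pointwise convergence of the singular integrals. For $1<p<\infty$, Mateu and Verdera \cite{MV} bounded the $L^p$ norm of a maximal Riesz transform by that of the transform itself. Dimension-free versions are due to Kucharski and Wr\'obel \cite{KW} for $p=2$, to Liu, Melentijevi\'c and Zhu \cite{LMZ} for $p\ge2$, and to Kucharski, Wr\'obel and Zienkiewicz \cite{KWZ} for all $1<p<\infty$ and all orders. These proofs write a truncated transform as an averaging operator applied to the full one. That approach does not reach $p=1$, where the weak type analogue of the Mateu--Verdera inequality is false \cite{MV}. In the same direction, Cao, Liu, Si and Yan \cite{CLSY} have studied a maximal operator with logarithmic kernel, with applications to maximal Riesz transforms. It satisfies a dimension-free weak $L\log L$ inequality, but it is not of weak type $(1,1)$. To our knowledge, no dimension-free weak type $(1,1)$ bound was available even for the maximal truncation of a single Riesz transform.

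For $f\in L^1(\R^n)$ and $\varepsilon>0$ we consider the vector valued function
$$R^\varepsilon f(x)=c_n\int_{|y|>\varepsilon}\frac{y}{|y|^{n+1}}f(x-y)\,dy,\qquad c_n=\frac{\Gamma((n+1)/2)}{\pi^{(n+1)/2}},$$
and the maximal Riesz transform
$$R_*f(x)=\sup_{\varepsilon>0}|R^\varepsilon f(x)|,\quad x\in\R^n,$$
where $|\cdot|$ is the Euclidean length. Our main result is the following.

\begin{Th}\label{vector}
There is an absolute constant $C$ such that, for every $n\ge1$, $f\in L^1(\R^n)$ and $\gamma>0$,
$$|\{x\in\R^n: R_*f(x)>\gamma\}|\le\frac{C}{\gamma}\|f\|_1 .$$
\end{Th}

Up to the value of the constant this contains the theorem of \cite{OSS}, which we do not use.

Theorem~\ref{vector} has a consequence in the setting of Betancor, Castro and Curbelo \cite{BCC}. Let $B_\lambda=\partial_r^2+\frac{2\lambda}{r}\partial_r$ be the Bessel operator. Let $\{W_t^{\lambda_1,\dots,\lambda_n}\}_{t>0}$ be the heat semigroup on $(0,\infty)^n$ associated in \cite{BCC} with the sum of the operators $B_{\lambda_j}$, each acting on its own variable. If the numbers $d_j=2\lambda_j+1$ are positive integers, this is the Euclidean heat semigroup of $\R^{d_1}\times\dots\times\R^{d_n}$ acting on functions $f(|z_1|,\dots,|z_n|)$, and the identification preserves the length of the gradient. Write $\W_t(y)=(4\pi t)^{-d/2}e^{-|y|^2/4t}$ for the heat kernel in any dimension $d$. The kernel $-\pi^{-1/2}\int_\tau^\infty\nabla\W_t(y)t^{-1/2}dt$ is the Riesz kernel multiplied by a function of $|y|$ that increases from $0$ to $1$. It is therefore an average of truncated Riesz kernels, and we obtain the next result.

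\begin{Cor}
Let $2\lambda_1,\dots,2\lambda_n$ be nonnegative integers. The operator
$$f\longmapsto\sup_{\tau>0}\Big|\int_\tau^\infty\nabla W_t^{\lambda_1,\dots,\lambda_n}f\,\frac{dt}{\sqrt t}\Big|$$
is of weak type $(1,1)$ with respect to $\prod_{j=1}^nx_j^{2\lambda_j}dx$, with a constant independent of $n$ and of $\lambda_1,\dots,\lambda_n$.
\end{Cor}

We turn to higher orders. Let $Y$ be a homogeneous polynomial of degree $k\ge1$ on $\R^m$. For $n\ge m$ we regard it as a polynomial in the first $m$ variables of $\R^n$. Away from the origin, the kernel of the Riesz transform $R_Y=Y(\partial)(-\Delta)^{-k/2}$ is
$$K_Y(y)=\frac1{\Gamma(k/2)}\int_0^\infty t^{k/2}\,Y(\partial)\W_t(y)\,\frac{dt}t .$$
When $Y$ is harmonic this is the familiar kernel
\begin{equation}\label{harm}
K_Y(y)=(-1)^kc_{n,k}\frac{Y(y)}{|y|^{n+k}},\qquad c_{n,k}=\frac{\Gamma((n+k)/2)}{\pi^{n/2}\Gamma(k/2)}.
\end{equation}
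We put
$$R_{Y,*}f(x)=\sup_{\varepsilon>0}\Big|\int_{|y|>\varepsilon}K_Y(y)f(x-y)\,dy\Big|,\quad x\in\R^n .$$

\begin{Th}\label{higher}
Let $Y$ be a homogeneous polynomial of degree $k\ge1$ on $\R^m$. For every $n\ge m$, the operators $R_{Y,*}$ and $R_Y$ are bounded from $L^1(\R^n)$ into $L^{1,\infty}(\R^n)$ with constants that depend only on $Y$. In particular, a product of $k$ first order Riesz transforms and its maximal truncation are of weak type $(1,1)$ with constants that depend only on $k$.
\end{Th}

For $k\ge3$ the vector valued version of Theorem~\ref{higher} is false (see Remark~\ref{false}).

The plan of our proofs resembles that of \cite{BCC}. There a maximal Riesz transform is compared with a model operator, the kernels are split into a local region, where two variables are comparable, and its complement, and the errors are controlled by Hardy type averages and a semigroup maximal operator. We carry out a splitting in the variable $|x-y|$, the local region being $\varepsilon<|x-y|\le2\varepsilon$. In \cite{BCC} the constants may depend on $n$, so the errors can be estimated by the absolute values of their kernels. For Theorem~\ref{vector} this is not enough, because the length of the Riesz kernel has integral of order $\sqrt n$ over the local region. The main new ingredient is an energy inequality with $L^1$ data for the Bessel wave equation satisfied by the averages over balls (Proposition~\ref{energy}).

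For the model operators we use the filling scheme of Chacon and Ornstein \cite{CO}. It is a discrete substitute for the decomposition by partial balayage that \cite{OSS} brought to this subject. Square functions outside the exceptional set of such a decomposition were estimated by Spector and Stockdale \cite{SS}. Testing an equation against a nonlinear function of its solution is a classical way to bound $g$-functions, see \cite[Chapter IV]{St2}.

We now list the known facts that we need. Let $\sigma_n=2\pi^{n/2}/\Gamma(n/2)$ be the area of the unit sphere of $\R^n$. By Stirling's formula,
\begin{equation}\label{stirling}
C^{-1}\sqrt n\le c_n\sigma_n\le C\sqrt n .
\end{equation}
The Poisson and conjugate Poisson kernels
$$P_t(y)=\frac{c_nt}{(t^2+|y|^2)^{(n+1)/2}},\qquad Q_t(y)=\frac{c_ny}{(t^2+|y|^2)^{(n+1)/2}}$$
have Fourier transforms $e^{-t|\xi|}$ and $-i\xi|\xi|^{-1}e^{-t|\xi|}$. We use the same letters for the convolution operators. Thus $Q_t=P_tR$, where the vector Riesz transform $R$ is an isometry in $L^2$. By subordination and the Hopf--Dunford--Schwartz theorem, the operator $P_*f=\sup_{t>0}P_t|f|$ satisfies
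\begin{equation}\label{poisson}
\|P_*f\|_{1,\infty}\le C\|f\|_1,\qquad \|P_*f\|_2\le C\|f\|_2,
\end{equation}
with $C$ independent of $n$ \cite[pp.~48--49]{St1}. If $f$ is smooth, its average $A(x,r)$ over the ball $B(x,r)$ solves the Euler--Poisson--Darboux equation
\begin{equation}\label{EPD}
\Delta_xA=B_{(n+1)/2}A=\partial_r^2A+\frac{n+1}r\,\partial_rA .
\end{equation}
Finally, in each fixed dimension $R_*$, $R_Y$ and $R_{Y,*}$ are of weak type $(1,1)$ \cite[Chapter II]{St2}, so finitely many values of $n$ can always be discarded.

Section~2 contains the proof of Theorem~\ref{vector} and Section~3 that of Theorem~\ref{higher}. The letter $C$ stands for positive constants, not always the same, that never depend on $n$. In Section~2 they are absolute, and in Section~3 they may depend on $Y$. The symbols $\nabla$ and $\Delta$ refer to the space variable only.

\section{Proof of Theorem~\ref{vector}}

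We assume that $n\ge48$. The kernel of $R^\varepsilon$ is bounded, so $R_*f\le\liminf_j R_*f_j$ pointwise whenever $f_j\to f$ in $L^1$. By sublinearity and homogeneity it is then enough to prove that
\begin{equation}\label{goal}
|\{R_*f>C\}|\le C\|f\|_1,\qquad 0\le f\in C_c^\infty(\R^n).
\end{equation}
We fix such a function $f$ for the whole section.

We begin with two auxiliary tools, which will also serve in Section~3. For $\rho>0$ consider the probability density
$$\nu_\rho(y)=\frac{2}{\sigma_n\rho^2}\,|y|^{2-n}\chi_{\{|y|\le\rho\}},$$
and set $Hf=\sup_{\rho>0}\nu_\rho*|f|$. In polar coordinates, $\nu_\rho*f(x)$ is the Hardy average $2\rho^{-2}\int_0^\rho S(r)\,r\,dr$ of the spherical means $S(r)$ of $f$ around $x$. If $r\le|y|\le2r$, then \eqref{stirling} gives
$$P_{r/\sqrt n}(y)\ge\frac{c_n}{2\sqrt n\,|y|^n}\Big(1+\frac1n\Big)^{-(n+1)/2}\ge\frac1{C\sigma_n|y|^n}.$$
Hence $\nu_\rho\le C\sum_{j\ge1}4^{-j}P_{2^{-j}\rho/\sqrt n}$, and \eqref{poisson} yields
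\begin{equation}\label{hardy}
\|HF\|_{1,\infty}\le C\|F\|_1,\qquad F\in L^1(\R^n).
\end{equation}

The second tool is the filling scheme, stopped after finitely many steps.

\begin{Prop}\label{filling}
Let $p$ be a bounded probability density on $\R^n$. There are nonnegative functions $g,w\in L^1\cap L^\infty$ such that
$$f=g+w-p*w,\qquad \|g\|_2^2\le2\|f\|_1,\qquad \int_{\R^n}\min(p*w,1)\,dx\le\|f\|_1 .$$
In particular, $|\{p*w>1\}|\le\|f\|_1$.
\end{Prop}

\begin{proof}
Let $w_0=0$ and $w_{j+1}=(f+p*w_j-1)_+$. This is an increasing sequence in $L^1\cap L^\infty$. The differences $e_j=w_{j+1}-w_j$ satisfy $0\le e_0\le f$ and $0\le e_j\le p*e_{j-1}$. Therefore
$$\|e_j\|_\infty\le\|p^{*j}*f\|_\infty\le\int_{\R^n}|\widehat p|^j|\widehat f|\,d\xi .$$
The last integral tends to $0$, because $|\widehat p(\xi)|<1$ for $\xi\ne0$. Choose $j$ with $e_j\le1$, and put $w=w_j$ and
$$g=f+p*w-w=\min(f+p*w,1)+e_j .$$
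Then $\int g=\int f$ and $\min(p*w,1)\le g\le2$, which gives all the assertions.
\end{proof}

We now split $R_*$. The local operator is
$$R_{loc}f(x)=\sup_{0<\varepsilon\le\varepsilon'\le2\varepsilon}|R^\varepsilon f(x)-R^{\varepsilon'}f(x)|,$$
and the model operator is
$$\mathcal Qf(x)=\sup_{\tau>0}\frac1\tau\int_\tau^{2\tau}|Q_tf(x)|\,dt .$$
The function $F(a)=(1+\frac1{na^2})^{-(n+1)/2}$ increases from $0$ to $1$ on $(0,\infty)$, and $Q_t(y)=c_ny|y|^{-n-1}F(|y|/(t\sqrt n))$. Consequently
$$Q_tf=\int_0^\infty R^{at\sqrt n}f\,dF(a).$$
Bernoulli's inequality gives $F(a)\le2a^2$ and $1-F(a)\le a^{-2}$, so $\int_0^\infty|\log a|\,dF(a)\le C$. If $\tau=\varepsilon/\sqrt n$ and $\tau\le t\le2\tau$, it follows that
$$|R^\varepsilon f-Q_tf|\le R_{loc}f\int_0^\infty(2+|\log_2a|)\,dF(a)\le CR_{loc}f .$$
Averaging in $t$ we get
$$R_*f\le CR_{loc}f+\mathcal Qf .$$
Thus \eqref{goal} follows from the next two statements.

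\begin{Cl}\label{Claim1}
$|\{R_{loc}f>C\}|\le C\|f\|_1$.
\end{Cl}

\begin{Cl}\label{Claim2}
$|\{\mathcal Qf>C\}|\le C\|f\|_1$.
\end{Cl}

We start with Claim~\ref{Claim1}. Write $\theta=r\partial_r$ and, for $\alpha>0$, consider the Hardy type operator
$$I_\alpha G(r)=\int_1^\infty G(ra)\,a^{-\alpha-1}\,da .$$
It commutes with $\theta$, and
\begin{equation}\label{Ialpha}
(\alpha-\theta)I_\alpha G=G,\qquad r^2I_\alpha G=I_{\alpha+2}(r^2G).
\end{equation}
We take $\beta=n/8$ and $b=\beta-2$, so that $b\ge n/12\ge4$. We regularize the ball averages $A(x,r)$ of $f$ by setting
$$U=bI_bA,\qquad V=\beta I_\beta U .$$
Both functions are nonnegative, both have integral $\|f\|_1$ in $x$ for each $r$, and
\begin{equation}\label{UV}
\theta U=b(U-A),\qquad \theta V=\beta(V-U).
\end{equation}
Explicitly, $U(\cdot,r)=k_r*f$, where
$$k_r(y)=\frac{b}{n+b}\,\frac n{\sigma_n}\,\min\big(r^{-n},\,r^b|y|^{-n-b}\big).$$
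Differentiating this kernel we see that
\begin{equation}\label{loglip}
-nU\le\theta U\le bU,\qquad r|\nabla U|\le(n+b)U .
\end{equation}
The upper bound for $\theta U$ has no counterpart for $A$, and it is the reason for the regularization.

Also $U(x,r)=\int k_1(y)f(x-ry)\,dy$, and $k_1$ has a finite second moment. The same is true for $V$ and its kernel. Hence $U$, $V$ and their derivatives of order at most two in $(x,r)$ are continuous functions of $r$ with values in $L^1\cap L^\infty$. This justifies the differentiations and integrations by parts below.

\begin{Prop}\label{energy}
For every $K>0$,
$$\int_0^\infty\int_{\{x:\,U(x,r)\le K\}}|\nabla U(x,r)|^2\,dx\;r\,dr\le CnK\|f\|_1 .$$
\end{Prop}

\begin{proof}
Replacing $f$ by $f/K$ we may assume that $K=1$. We first find an equation for $U$. Equation \eqref{EPD} says that $r^2\Delta A=\theta(\theta+n)A$. By \eqref{UV}, $bA=(\beta-\theta)U-2U$. Using \eqref{Ialpha} we get
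$$r^2\Delta U=\theta(\theta+n)\,bI_\beta A=\theta(\theta+n)\Big(U-\frac2\beta V\Big).$$
Since $n=8\beta$, \eqref{UV} gives $\theta(\theta+n)V=9\beta\,\theta V-\beta\,\theta U$. Therefore
\begin{equation}\label{eqU}
r^2\Delta U=\theta^2U+(n+2)\,\theta U-18\,\theta V .
\end{equation}

For $u\ge0$ let $\Phi(u)=2(\sqrt{1+u}-1)$ and $\psi(u)=-\Phi''(u)=\frac12(1+u)^{-3/2}$. Then
\begin{equation}\label{Phi}
0\le\Phi(u)\le u,\qquad 0<\Phi'(u)\le1,\qquad u\psi(u)\le1,\qquad 0\le-u\psi'(u)\le\tfrac32\psi(u).
\end{equation}
We introduce three functions of $r$, all the integrals being over $\R^n$:
$$\mathcal A=\int\psi(U)\,r^2|\nabla U|^2dx,\qquad \mathcal B=\int\psi(U)(\theta U)^2dx,$$
$$\mathcal N=18\int\big(\Phi'(U)-\Phi'(V)\big)\,\theta V\,dx .$$
They are nonnegative. For $\mathcal N$ this holds because $\theta V=\beta(V-U)$ and $\Phi'$ is decreasing.

As is usual for damped wave equations, we combine two multipliers. First we multiply \eqref{eqU} by $\Phi'(U)$ and integrate in $x$. We obtain
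\begin{equation}\label{id1}
\mathcal A+\mathcal N=\mathcal B+\theta E_1,
\end{equation}
where
$$E_1=\int\big(\Phi'(U)\,\theta U+(n+2)\Phi(U)-18\,\Phi(V)\big)\,dx .$$

Next we multiply \eqref{eqU} by $\psi(U)\,\theta U$ and integrate. For the two second order terms we have
\begin{align*}
\int\psi(U)\,\theta U\,r^2\Delta U\,dx&=\mathcal A-\frac12\theta\mathcal A-\frac12\int\psi'(U)\,\theta U\,r^2|\nabla U|^2dx,\\
\int\psi(U)\,\theta U\,\theta^2U\,dx&=\frac12\theta\mathcal B-\frac12\int\psi'(U)(\theta U)^3dx .
\end{align*}
To treat the term containing $V$, let $\Psi=\Phi(U)+\Phi'(U)(V-U)-\Phi(V)$. Then $0\le\Psi\le U+V$ and
$$\theta\Psi=-\psi(U)\,\theta U\,(V-U)+\big(\Phi'(U)-\Phi'(V)\big)\,\theta V .$$
Together with \eqref{UV} this gives
$$18\int\psi(U)\,\theta U\,\theta V\,dx=\beta\mathcal N-18\beta\,\theta\int\Psi\,dx .$$
Collecting the terms we arrive at
\begin{equation}\label{id2}
(n+2)\mathcal B=\mathcal A+\beta\mathcal N+\frac12\int|\psi'(U)|\,\theta U\,\big(r^2|\nabla U|^2-(\theta U)^2\big)\,dx-\theta E_2,
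\end{equation}
where $E_2=\frac12\mathcal A+\frac12\mathcal B+18\beta\int\Psi\,dx$.

By \eqref{loglip} and \eqref{Phi}, the integrand in \eqref{id2} is at most $\frac32b\,\psi(U)r^2|\nabla U|^2$ where $\theta U\ge0$, and at most $\frac32n\,\psi(U)(\theta U)^2$ where $\theta U<0$. Hence
$$\frac n4\,\mathcal B\le\Big(1+\frac{3b}4\Big)\mathcal A+\beta\mathcal N-\theta E_2\le\frac n8(\mathcal A+\mathcal N)-\theta E_2 .$$
Inserting this in \eqref{id1} we find that
\begin{equation}\label{mono}
\frac12(\mathcal A+\mathcal N)\le\theta\Big(E_1-\frac4nE_2\Big).
\end{equation}
Again by \eqref{loglip} and \eqref{Phi}, we have $|E_1|\le Cn\|f\|_1$ and $0\le E_2\le Cn^2\|f\|_1$ for every $r>0$. Integrating \eqref{mono} with respect to $dr/r$ we conclude that $\int_0^\infty\mathcal A\,dr/r\le Cn\|f\|_1$. Since $\psi\ge\psi(1)>0$ on $[0,1]$, the proposition follows.
\end{proof}

Let $\mathcal G=\{Hf\le1\}$. By \eqref{hardy}, the complement of $\mathcal G$ has measure at most $C\|f\|_1$. The next proposition shows that, on $\mathcal G$, the function $U$ is large only for few radii.

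\begin{Prop}\label{levels}
For every $K\ge16$,
$$\int_0^\infty|\{x\in\mathcal G:U(x,r)>K\}|\,\frac{dr}r\le\frac C{K^2}\|f\|_1 .$$
\end{Prop}

\begin{proof}
Fix $r>0$ and let $\rho=4r/\sqrt K\le r$. The function $|y|^{2-n}$ is superharmonic, so its average over a ball does not exceed its value at the center. Taking supports into account, the convolution of $\nu_\rho$ with the normalized characteristic function of $B(0,s)$ is at most $(s+\rho)^2\rho^{-2}\nu_{s+\rho}$. Hence, for $x\in\mathcal G$ and $a\ge1$,
$$\big(\nu_\rho*A(\cdot,ra)\big)(x)\le\frac{4a^2r^2}{\rho^2}=\frac{a^2K}4 .$$
Integrating against $b\,a^{-b-1}da$ we get
$$\big(\nu_\rho*U(\cdot,r)\big)(x)\le\frac K4\,\frac b{b-2}\le\frac K2,\qquad x\in\mathcal G .$$
Let $u=\min(U(\cdot,r),K)$. At the points of $\mathcal G$ where $U(x,r)>K$ we then have $u-\nu_\rho*u\ge K/2$. On the other hand, since $\nu_\rho$ is radial,
$$\|u-\nu_\rho*u\|_2^2\le\int\|u-u(\cdot-y)\|_2^2\,\nu_\rho(y)\,dy\le\int\|y\cdot\nabla u\|_2^2\,\nu_\rho(y)\,dy\le\frac{\rho^2}n\|\nabla u\|_2^2 .$$
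Chebyshev's inequality gives
$$|\{x\in\mathcal G:U(x,r)>K\}|\le\frac{64\,r^2}{nK^3}\int_{\{x:\,U(x,r)\le K\}}|\nabla U|^2dx .$$
It remains to integrate in $r$ and apply Proposition~\ref{energy}.
\end{proof}

We can now prove Claim~\ref{Claim1}. By the divergence theorem,
$$\nabla A(x,r)=\frac n{\sigma_nr}\int_{S^{n-1}}\omega\,f(x+r\omega)\,d\omega .$$
We use polar coordinates, substitute $A=U-\theta U/b$ and integrate by parts in $r$. This gives
\begin{align*}
R^{\varepsilon'}f(x)-R^\varepsilon f(x)&=\frac{c_n\sigma_n}n\int_\varepsilon^{\varepsilon'}\nabla A(x,r)\,dr\\
&=\frac{c_n\sigma_n}n\Big\{\Big(1+\frac1b\Big)\int_\varepsilon^{\varepsilon'}\nabla U(x,r)\,dr-\frac1b\Big[r\nabla U(x,r)\Big]_{r=\varepsilon}^{r=\varepsilon'}\Big\}.
\end{align*}
By \eqref{loglip}, $r|\nabla U|/b\le13U$. From \eqref{stirling} and the Cauchy--Schwarz inequality we deduce that $R_{loc}f\le C(T_1+T_2+T_3)$, where
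\begin{align*}
T_1(x)&=\frac1{\sqrt n}\sup_{r>0}U(x,r),\\
T_2(x)&=\Big(\frac1n\int_0^\infty\chi_{\{U(x,r)\le16\}}|\nabla U(x,r)|^2\,r\,dr\Big)^{1/2},\\
T_3(x)&=\frac1{\sqrt n}\int_0^\infty\chi_{\{U(x,r)>16\}}|\nabla U(x,r)|\,dr .
\end{align*}

Suppose that $T_1(x)>16e$. Since $\theta U\ge-nU$, we have $U(x,r)>16\sqrt n$ on some interval $[r_0,e^{1/n}r_0]$, whose measure with respect to $dr/r$ is $1/n$. Proposition~\ref{levels} with $K=16\sqrt n$ leads to
\begin{equation}\label{T1}
|\{x\in\mathcal G:T_1(x)>16e\}|\le C\|f\|_1 .
\end{equation}
Proposition~\ref{energy} with $K=16$ gives
\begin{equation}\label{T2}
\|T_2\|_2^2\le C\|f\|_1 .
\end{equation}
For $T_3$ we separate the regions $2^j<U\le2^{j+1}$, $j\ge4$. On each of them we apply the Cauchy--Schwarz inequality and Propositions~\ref{energy} and \ref{levels}. We obtain
\begin{equation}\label{T3}
\int_{\mathcal G}T_3\,dx\le\frac C{\sqrt n}\sum_{j\ge4}\big(2^{-2j}\|f\|_1\big)^{1/2}\big(n2^j\|f\|_1\big)^{1/2}\le C\|f\|_1 .
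\end{equation}
Claim~\ref{Claim1} follows from \eqref{T1}, \eqref{T2}, \eqref{T3} and the bound for the complement of $\mathcal G$. \qed

\medskip

We pass to Claim~\ref{Claim2}. By monotone convergence it suffices to treat the operator $\mathcal Q_\delta$ in which the supremum is restricted to $\tau\ge\delta$, with constants independent of $\delta>0$. We apply Proposition~\ref{filling} with $p=P_\delta$. Taking Fourier transforms we see that
$$Q_tf=P_tRg-\int_t^{t+\delta}\nabla P_sw\,ds .$$
Define
$$h(x,s)=\frac\delta s\,P_sw(x),\qquad S(x)=\Big(\int_\delta^\infty|\nabla h(x,s)|^2\,s\,ds\Big)^{1/2}.$$
For $\tau\ge\delta$ we have
$$\frac1\tau\int_\tau^{2\tau}\int_t^{t+\delta}|\nabla P_sw|\,ds\,dt\le\frac1\tau\int_\tau^{3\tau}|\nabla h|\,s\,ds\le2S .$$
Therefore
\begin{equation}\label{Qdelta}
\mathcal Q_\delta f\le P_*(|Rg|)+2S .
\end{equation}
By \eqref{poisson} and Proposition~\ref{filling},
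\begin{equation}\label{good}
\|P_*(|Rg|)\|_2^2\le C\|g\|_2^2\le C\|f\|_1 .
\end{equation}

To estimate $S$ we use a second Bessel equation. Since $sh$ is harmonic in the upper half-space, $\Delta h+B_1h=0$, that is,
$$s\,\Delta h+s\,\partial_s^2h+2\,\partial_sh=0 .$$
Let $\Phi_0(u)=u/(1+u)$ and $J(s)=s\int_{\R^n}\Phi_0(h(x,s))\,dx$. Each derivative of the Poisson kernel is bounded by a multiple of the kernel, locally uniformly in $s>0$. So we may differentiate under the integral sign and integrate by parts, and the equation gives
$$J''(s)=s\int_{\R^n}\Phi_0''(h)\big(|\nabla h|^2+(\partial_sh)^2\big)\,dx\le0 .$$
Thus $J$ is nonnegative and concave on $(0,\infty)$. This implies that $J'\ge0$ and $J'(\delta)\le J(\delta)/\delta$. Since $h(\cdot,\delta)=P_\delta w$ and $\Phi_0(u)\le\min(u,1)$, we deduce that
$$\int_\delta^\infty\int_{\R^n}\frac{2\,|\nabla h|^2}{(1+h)^3}\,dx\;s\,ds\le J'(\delta)\le\int_{\R^n}\min(P_\delta w,1)\,dx\le\|f\|_1 .$$
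The quotient $P_s(y)/s$ decreases with $s$, and $w\ge0$. Hence $h(x,s)\le1$ for all $s\ge\delta$ whenever $P_\delta w(x)\le1$. We conclude that
\begin{equation}\label{bad}
\int_{\{P_\delta w\le1\}}S^2\,dx\le4\|f\|_1 .
\end{equation}
As $|\{P_\delta w>1\}|\le\|f\|_1$, Claim~\ref{Claim2} is a consequence of \eqref{Qdelta}, \eqref{good} and \eqref{bad}. This completes the proof of Theorem~\ref{vector}. \qed

\begin{Rm}
Since $A\le13U$, estimate \eqref{T1} contains the bound $C\sqrt n$ for the weak type $(1,1)$ constant of the centered Hardy--Littlewood maximal operator. The bound $C\sqrt n\log n$ of \cite{SS} would have left a factor $\log n$ in the estimate of $T_1$.
\end{Rm}

\section{Proof of Theorem~\ref{higher}}

As in Section~2, we may assume that $n\ge m+2$ and $0\le f\in C_c^\infty(\R^n)$. We write $y=(y',y'')\in\R^m\times\R^{n-m}$. For a function $F$ on $\R^m$ we put $F_t(y')=t^{-m/2}F(y'/\sqrt t)$. The function $\eta=Y(\partial)\W_1/\Gamma(k/2)$ on $\R^m$ is a Schwartz function with integral zero, and
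$$K_Y(y)=\int_0^\infty\eta_s(y')\,\W_s(y'')\,\frac{ds}s .$$
Let $\zeta(u)=\min(1,(u-1)_+)$. The model kernels are now
$$K^\tau(y)=\int_0^\infty\zeta(s/\tau)\,\eta_s(y')\,\W_s(y'')\,\frac{ds}s,\qquad\tau>0,$$
which belong to $L^2\cap L^\infty$. We shall prove two statements.

\begin{Cl}\label{Claim3}
The operator $f\mapsto\sup_{\varepsilon>0}|(K_Y\chi_{\{|y|>\varepsilon\}}-K^{\varepsilon^2/n})*f|$ is of weak type $(1,1)$ with constant $C$.
\end{Cl}

\begin{Cl}\label{Claim4}
The operator $f\mapsto\sup_{\tau>0}|K^\tau*f|$ is of weak type $(1,1)$ with constant $C$.
\end{Cl}

Together they give the estimate for $R_{Y,*}$. The estimate for $R_Y$ follows from Claim~\ref{Claim4}, because $K^\tau*f\to R_Yf$ in $L^2$ as $\tau\to0$ (see \eqref{mult} below).

We first prove Claim~\ref{Claim3}. Let $\tau=\varepsilon^2/n$ and $z=Dy=(y'/2,y'')$. Then $|y|/2\le|z|\le|y|$ and $|\eta_s(y')|\,\W_s(y'')\le C\,\W_s(z)$. If $|y|>\varepsilon$, we use that $1-\zeta(u)\le2/u$ and get
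$$|K_Y(y)-K^\tau(y)|\le C\int_0^\infty\frac\tau s\,\W_s(z)\,\frac{ds}s=C\,\frac{4\varepsilon^2}{\sigma_n|z|^{n+2}} .$$
If $|y|\le\varepsilon$, we use that $\zeta(u)\le u$ and get
$$|K^\tau(y)|\le\frac C\tau\int_0^\infty\W_s(z)\,ds=C\,\frac n{n-2}\,\frac{|z|^{2-n}}{\sigma_n\varepsilon^2} .$$
In both cases the kernel in Claim~\ref{Claim3} is bounded by
$$\frac C{\sigma_n|z|^n}\min\Big(\frac{|z|}\varepsilon,\frac\varepsilon{|z|}\Big)^2\le C\sum_{j\ge0}4^{-j}\nu_{2^j\varepsilon}(z).$$
Since $\det D=2^{-m}$, the operator is dominated by $C\,H(f\circ D^{-1})(Dx)$, and \eqref{hardy} gives the claim. \qed

\medskip

We now prove Claim~\ref{Claim4}, beginning with the estimate in $L^2$. We have
\begin{equation}\label{mult}
\widehat{K^\tau}(\xi)=\frac{Y(i\xi)}{|\xi|^k}\,M(\tau|\xi|^2),\qquad M(v)=\frac1{\Gamma(k/2)}\int_0^\infty\zeta(u/v)\,u^{k/2-1}e^{-u}\,du .
\end{equation}
The function $M_0(v)=M(v)-e^{-\sqrt v}$ satisfies $|M_0(v)|+v|M_0'(v)|\le C\min(\sqrt v,1/v)$. For $g\in L^2$ we can write $K^\tau*g=P_{\sqrt\tau}R_Yg+Z_\tau$, where $Z_\tau=M_0(-\tau\Delta)R_Yg$. Moreover,
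$$\sup_{\tau>0}|Z_\tau|^2\le\int_0^\infty\big(|Z_\tau|^2+|\tau\partial_\tau Z_\tau|^2\big)\frac{d\tau}\tau .$$
Plancherel's theorem, \eqref{poisson} and the bound $|Y(\xi)|\le C|\xi|^k$ lead to
\begin{equation}\label{L2}
\Big\|\sup_{\tau>0}|K^\tau*g|\Big\|_2\le C\|g\|_2 .
\end{equation}

We shall apply Proposition~\ref{filling} to a density built from kernels with polynomial decay in $y'$. Let $\varphi$ be the probability density on $\R^m$ proportional to $(1+|y'|^2)^{-(m+2)/2}$, and let
$$p(y)=\frac14\int_1^\infty\varphi_t(y')\,\W_t(y'')\,t^{-5/4}\,dt .$$
This is a bounded probability density on $\R^n$. Our aim is the pointwise inequality
\begin{equation}\label{domin}
|K^\tau-K^\tau*p|\le Cp,\qquad\tau\ge1 .
\end{equation}

We need an elementary estimate on $\R^m$. If $|F|+|\nabla F|+|G|\le C\varphi$, then
\begin{equation}\label{conv}
\Big|F_s*G_t-F_s\int_{\R^m}G\Big|\le C\sqrt{t/s}\;\varphi_s,\qquad0<t\le s .
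\end{equation}
By scaling we may take $s=1$, and we have to bound $\int|F(y'-v)-F(y')|\,|G_t(v)|\,dv$. Where $|v|\le(1+|y'|)/2$ the difference is at most $C|v|\varphi(y')$, and $\int|v|\,|G_t(v)|\,dv\le C\sqrt t$. On the remaining region $|G_t(v)|\le Ct|v|^{-m-2}\le Ct\varphi(y')$, and the integral of $|G_t|$ over that region is at most $Ct$. Its contribution is therefore at most $Ct\varphi(y')$, and \eqref{conv} is proved.

Fix $\tau\ge1$. Let $a(s)=\zeta(s/\tau)/s$ for $s>0$, and $a(s)=0$ for $s\le0$. Then $a$ vanishes on $(-\infty,1]$, and for $s>0$ we have $0\le a(s)\le1/s$ and $|a'(s)|\le C/s^2$. By the semigroup property in the variable $y''$,
$$(K^\tau-K^\tau*p)(y)=\frac14\int_1^\infty\W_s(y'')\int_1^\infty d_{s,t}(y')\,t^{-5/4}\,dt\,ds,$$
where
$$d_{s,t}=a(s)\,\eta_s-a(s-t)\,\eta_{s-t}*\varphi_t,$$
and the second term is absent when $t\ge s$. We distinguish three ranges of $t$.

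If $t\le s/2$, we use that $|a(s)-a(s-t)|\le Ct/s^2$, that $|\eta_s-\eta_{s-t}|\le C(t/s)\varphi_s$, and \eqref{conv} with $F=\eta$ and $G=\varphi$. We obtain
$$|d_{s,t}|\le C\,t^{1/2}s^{-3/2}\varphi_s .$$
If $s/2<t<s$, we apply \eqref{conv} with $F=\varphi$ and $G=\eta$. Since $\int\eta=0$, this gives $|\eta_{s-t}*\varphi_t|\le C\sqrt{(s-t)/s}\;\varphi_s$, and so
$$|d_{s,t}|\le C\,s^{-1/2}(s-t)^{-1/2}\varphi_s .$$
If $t\ge s$, then $|d_{s,t}|\le Cs^{-1}\varphi_s$. Integrating the three bounds we get
$$\int_1^\infty|d_{s,t}|\,t^{-5/4}\,dt\le C\,s^{-5/4}\varphi_s,\qquad s\ge1,$$
and \eqref{domin} follows from the definition of $p$.

Let $f=g+w-p*w$ be the decomposition of Proposition~\ref{filling}. Since $w\ge0$, \eqref{domin} implies that
$$\sup_{\tau\ge1}|K^\tau*f|\le\sup_{\tau\ge1}|K^\tau*g|+C\,p*w .$$
By \eqref{L2} and Proposition~\ref{filling},
$$\Big|\Big\{\sup_{\tau\ge1}|K^\tau*f|>C\Big\}\Big|\le C\|g\|_2^2+|\{p*w>1\}|\le C\|f\|_1 .$$
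A dilation gives the same inequality for the supremum over $\tau\ge\delta$, for any $\delta>0$. Letting $\delta\to0$ and using homogeneity in $f$ we obtain Claim~\ref{Claim4}, and with it Theorem~\ref{higher}. \qed

\begin{Rm}\label{false}
Let $n\ge2k$, and consider the vector of the transforms $R_Y$ with $Y(y)=y_{i_1}\cdots y_{i_k}$, $i_1<\dots<i_k$. By \eqref{harm}, its kernel has length $c_{n,k}\Theta(y/|y|)|y|^{-n}$, where $\Theta(\omega)^2=\sum\omega_{i_1}^2\cdots\omega_{i_k}^2\le1$. The mean of $\Theta$ over the sphere is at least the mean of $\Theta^2$, which equals
$$\binom nk\frac1{n(n+2)\cdots(n+2k-2)}$$
and is bounded below by a positive constant depending only on $k$. Testing on an approximate identity, we see that the weak type $(1,1)$ constant of this vector is at least $c_{n,k}\sigma_n/n$ times the mean of $\Theta$. This is of order $n^{k/2-1}$. Hence Theorem~\ref{vector} has no analogue for $k\ge3$, even without truncations. We do not settle here the case of the maximal truncation of the vector of order two.
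\end{Rm}

\end{document}
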